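\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{definition}
\newtheorem*{intro-definition}{Definition}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{Cor}{Corollary}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{miniremark}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\HH}{\mathscr H}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\restrict}{\mathop{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\book}{book}
\DeclareMathOperator{\Der}{D}

\title{Traces of varifolds: boundaries of class $1$ and almost everywhere
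uniqueness of tangent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose the first variation of an $m$ dimensional varifold is finite away from
an $m-1$ dimensional submanifold $B$ of class $1$. We prove that it is finite
across $B$. We also prove that, at $\HH^{m-1}$ almost every point of $B$, the
varifold has exactly one tangent varifold, a superposition of half-planes, and
that the first variation on $B$ is determined by the resultant of their
conormals. Neither rectifiability nor a density bound is assumed. Hence every
varifold with locally bounded first variation has unique tangent cones almost
everywhere on every rectifiable set of dimension $m-1$. As applications, we
obtain unique tangent cones at almost all boundary points of area minimising
integral currents with arbitrary boundary, traces of functions of generalised
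bounded variation on varifolds, and connectedness properties and finite
geodesic diameter for boundaries of class $1$.
\end{abstract}

\paragraph{MSC-classes 2020} 49Q15 (Primary); 49Q05, 49Q20, 42B25, 53A07
(Secondary).

\tableofcontents

\section{Introduction}

The following assumptions are in force for the whole introduction.

\medskip\noindent
\textbf{General hypotheses.} \emph{The integers $m$ and $n$ satisfy $2\le m\le
n$, the set $U$ is open in $\R^n$, and $V$ is an $m$ dimensional varifold in
$U$.}
\medskip

If $m=n$, then varifolds with locally bounded first variation correspond to
nonnegative functions of locally bounded variation. The fine theory of such
functions rests on their traces on hypersurfaces of class $1$, see
\cite[Section 3.7]{AFP}. If $m<n$, then Allard's theory \cite{All72} describes
$V$ at $\|V\|$ almost all points and thus gives no information on sets of
dimension $m-1$. Yet these sets carry the boundary of $V$, its junctions, and
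the jumps of functions on $V$. All three matter in the work of Menne and
Scharrer on connectedness and geodesic diameter \cite{MSII,MSIII}. They require
their boundaries to be of class $2$, and they propose the development of a
theory of functions of bounded variation on varifolds. In this paper, we
establish the trace theorem for varifolds and apply it to both topics.

\subsection*{Books}

A function of bounded variation has two values along a hypersurface. For a
varifold, their place is taken by a measure on the sphere of normal directions.

\begin{intro-definition}
Suppose $T\in\mathbf G(n,m-1)$, the unit sphere of $T^\perp$ is denoted by
$\Sigma(T)$, and $\mu$ is a finite Borel measure over $\Sigma(T)$.

Then, the \emph{pages} with spine $T$ are the half-planes
$H(T,\nu)=\{t+\sigma\nu: t\in T,\ \sigma>0\}$ for $\nu\in\Sigma(T)$, and we
define the $m$ dimensional varifold
\[
 \book(T,\mu)=\int \mathbf v_m(H(T,\nu))\ud\mu\,\nu .
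\]
\end{intro-definition}

We write $V_{b,r}$ for the image of $V$ under $x\mapsto(x-b)/r$.

\subsection*{Boundaries of class $1$}

Our main result is the following.

\begin{Thm}[see \ref{thm:C1}]\label{Thm:main}
Suppose $B$ is a relatively closed $m-1$ dimensional submanifold of class $1$
of $U$, $\|V\|(B)=0$, and $\|\delta V\|(K\setminus B)<\infty$ whenever $K$ is a
compact subset of $U$.

Then, the following three statements hold.
\begin{enumerate}
\item $\|\delta V\|$ is a Radon measure over $U$.
\item For $\HH^{m-1}$ almost all $b\in B$, there exists a measure $\mu_b$, the
\emph{trace} of $V$ at $b$, such that
\[
 V_{b,r}\to\book(\Tan(B,b),\mu_b)\quad\text{as $r\to0+$}.
\]
\item The total mass of $\mu_b$ is locally $\HH^{m-1}$ summable on $B$, and
\[
 (\delta V)\restrict B=-\Big(\int\nu\ud\mu_b\,\nu\Big)\,\HH^{m-1}\restrict B .
\]
\end{enumerate}
\end{Thm}

Statement (1) is due to Allard \cite[3.1]{All75} for smooth $B$. It is used for
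class $2$ in \cite[9.1]{MSII} and was extended to class $1,\alpha$ by Bourni
\cite{Bou}. In those cases, a suitable distance function to $B$ has second
derivatives whose tangential part is summable in the normal direction, and there
is a monotonicity formula at the boundary. For class $1$, these tools are not
available. To our knowledge, (2) and (3) are new in this generality even if $B$
is a plane. The closest result that we know is De Masi's theorem \cite{DM} for
free boundaries. It assumes a lower density bound and $p$-th power summable mean
curvature with $p>1$, and shows that the part of the boundary measure with
positive lower and finite upper $m-1$ dimensional density is rectifiable.

Theorem \ref{Thm:main} is the local form of a scale invariant estimate.

\begin{Thm}[see \ref{thm:graph}]\label{Thm:estimate}
There exist $\epsilon>0$ and $C<\infty$, determined by $n$, with the following
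property.

If $U=\R^n$, $\Gamma$ is the graph of $A:\R^{m-1}\to\R^{n-m+1}$ with $\Lip
A\le\epsilon$, $\spt\|V\|$ is compact, $\|V\|(\Gamma)=0$, and
$\Delta=\|\delta V\|(\R^n\setminus\Gamma)<\infty$, then the conclusions of
Theorem \ref{Thm:main} hold with $B=\Gamma$, and
\begin{gather*}
 \|\delta V\|(\R^n)+\int_\Gamma\|\mu_b\|\ud\HH^{m-1}\,b\le C\Delta,\\
 \HH^{m-1}\big(\Gamma\cap\{b:\sup_{r>0}r^{-m}\|V\|\,\mathbf B(b,r)>\tau\}\big)
 \le C\Delta/\tau\quad\text{for $\tau>0$}.
\end{gather*}
\end{Thm}

\subsection*{Uniqueness of tangent cones}

If $\|\delta V\|$ is a Radon measure, then Theorem \ref{Thm:main} applies to
every $m-1$ dimensional submanifold of class $1$.

\begin{Thm}[see \ref{cor:rect} and \ref{rem:integral}]\label{Thm:unique}
Suppose $\|\delta V\|$ is a Radon measure and $E$ is a countably
$(\HH^{m-1},m-1)$ rectifiable subset of $U$.

Then, at $\HH^{m-1}$ almost every $b\in E$, the varifolds $V_{b,r}$ converge to
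a book as $r\to0+$. If $V$ is integral, then this book has finitely many pages,
each with integer multiplicity.
\end{Thm}

The dimension $m-1$ cannot be lowered. Kol\'a\v r \cite{Kol} constructed a
stationary two-dimensional varifold with more than one tangent varifold at a
point. Its product with $\R^{m-2}$ has this behaviour at every point of an
$m-2$ dimensional plane.

Earlier uniqueness theorems for books concern special classes. Allard and
Almgren \cite{AA} and Liang \cite{Lia} treat stationary one-dimensional
varifolds, and Simon \cite{Sim93} treats multiplicity one classes. For integral
varifolds with bounded mean curvature, Naber and Valtorta \cite{NV} prove that
the spine is unique almost everywhere in each stratum and leave the uniqueness
of the cross section open; see \ref{rem:NV}. Theorem \ref{Thm:unique} needs no
structure beyond a first variation which is a measure. In particular, it applies
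at the boundary in Plateau's problem.

\begin{Cor}[see \ref{thm:currents}]\label{Cor:currents}
Suppose $R$ is an $m$ dimensional absolutely area minimising integral current in
$\R^n$.

Then, $R$ has a unique tangent cone at $\|\partial R\|$ almost every point.
\end{Cor}

No hypothesis is made on the regularity or the multiplicity of $\partial R$. For
sufficiently regular boundaries, uniqueness is known at every point if $m=2$,
see \cite{DNS}, and at the points of least possible density for general $m$, see
Fleschler \cite{Fle}. Our statement covers all densities and all boundaries, at
the price of an exceptional set.

\subsection*{Traces of functions of generalised bounded variation}

We use the distributional boundary $V\partial E$ and the class $\mathbf T(V)$ of
generalised weakly differentiable functions from \cite{Men16}, and the notion of
generalised bounded variation from \cite[4.2]{MSII}. Let
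$\overline\R=[-\infty,\infty]$.

\begin{Thm}[see \ref{thm:BV}]\label{Thm:BV}
Suppose $\|\delta V\|$ is a Radon measure, $B$ is an $m-1$ dimensional
submanifold of class $1$ of $U$, and $f$ has generalised bounded variation with
respect to $V$.

Then, at $\HH^{m-1}$ almost every $b\in B$, the pair $(V,f)$ has a unique
blow-up. It is described by a measure $\mu_b^f$ over
$\Sigma(\Tan(B,b))\times\overline\R$, which records the values of $f$ on the
pages. For almost all $t$, there holds
\[
 (V\partial\{f>t\})\restrict B=\Big(\int(1_{\tau>t}-1_{f(b)>t})\,\nu
 \ud\mu_b^f\,(\nu,\tau)\Big)\,\HH^{m-1}\restrict B .
\]
If $f\in\mathbf T(V)$, then, for $\HH^{m-1}$ almost all $b\in B$, the conormals
of the pages on which $f$ takes any given value other than $f(b)$ have
resultant zero.
\end{Thm}

For instance, a member of $\mathbf T(V)$ has a single trace almost everywhere
along a stationary triple junction with multiplicity one. Where four sheets meet
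in two opposite pairs, it may have two traces. This is the mechanism behind
\cite[Example 1]{MSII}.

\subsection*{Connectedness and geodesic diameter}

The results of \cite{MSII} on Dirichlet boundary data now extend from class $2$
to class $1$.

\begin{Cor}[see \ref{thm:connected}]\label{Cor:connected}
Suppose $B$ is as in Theorem \ref{Thm:main}, $\|V\|(B)=0$,
$\Theta^m(\|V\|,x)\ge1$ for $\|V\|$ almost all $x$, and $\delta V=-h\|V\|$ in
$U\setminus B$ for some $h\in\mathbf L_m^{\mathrm{loc}}(\|V\|,\R^n)$.

Then, every decomposition of $V$ is locally finite. If $\spt\|V\|$ is connected,
then $V$ is indecomposable of type $\mathscr E(U,\R)$. If, in addition, $m=2$,
$U=\R^n$, and $\spt\|V\|$ is compact, then $\spt\|V\|$ has finite geodesic
diameter.
\end{Cor}

\subsection*{The method}

We straighten $\Gamma$ by coordinates $(y,s,\omega)$, where $y$ runs along
$\Gamma$, $s$ is comparable to the distance from $\Gamma$, and $\omega$ is a
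normal direction. Each smooth function $\psi$ on the sphere yields a bounded
vector field, essentially the gradient of the $1$-homogeneous extension of
$\psi$, whose flux measures the $\psi$ moment of the pages. Its divergence is
quadratic in the tilt of $V$ but contains a term linear in the curvature of
$\Gamma$, which is not summable. An explicit correction removes that term.

The moments then behave like martingales in the scale. Their derivative is a
tangential divergence of a square summable quantity plus a summable remainder.
This bounds the nontangential maximal function of the density ratios in
$\mathbf L_1$ by the tilt energy. In turn, the tilt energy is bounded by
$\|\delta V\|$ plus $\epsilon^2$ times the $\mathbf L_1$ norm of that maximal
function. For small $\epsilon$, the two estimates close, and convergence of the
moments follows as in Fatou's theorem.

Several tools are borrowed from elliptic boundary value problems. The
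coordinates follow David, Feneuil, and Mayboroda \cite{DFM}. The correction is a
pointwise version of the integration by parts in Dahlberg's bilinear estimate
\cite{Dah}. The estimate in \ref{lem:synthesis} belongs to the theory of tent
spaces of Coifman, Meyer, and Stein \cite{CMS}.

\subsection*{Possible lines of further study}

We do not decide whether Theorem \ref{Thm:main}\,(1)\,(3) hold for Lipschitzian
graphs with large constant. Nor do we decide whether the density of $\|V\|$
exists $\HH^{m-1}$ almost everywhere on purely unrectifiable sets, as it does if
$m=n$.

\section{Notation}

\paragraph{Basic sources} For varifolds and currents, we follow \cite{All72} and
\cite{Fed}. For $V\partial E=(\delta V)\restrict E-\delta(V\restrict E\times
\mathbf G(n,m))$, decompositions, and indecomposability, we follow \cite{Men16}
and \cite{MSII}. The variation measure $\|\delta V\|$ is defined on open sets by
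duality and extended by outer regularity.

\paragraph{Modifications} A plane $S$ is identified with the orthogonal
projection onto it, $S^\perp=1-S$, and $\dive_S\theta=S\bullet\Der\theta$. Linear
maps carry the Hilbert--Schmidt norm, so that $S\bullet P^\perp=|S-P|^2/2$ for
$S,P\in\mathbf G(n,m)$. The total mass of a finite measure $\mu$ is $\|\mu\|$.

\paragraph{Conventions} We fix $2\le m\le n$ and let $k=m-1$ and $d=n-k$. For a
function $g$ on $\R^k$, we put $g_r(\xi)=r^{-k}g(\xi/r)$. The norm of $\mathbf
L_p(\R^k)$ is $\|\cdot\|_p$, the Lebesgue measure of $O\subset\R^k$ is $|O|$, and
$\mathbf M$ is the Hardy--Littlewood maximal operator. We fix nonnegative smooth
functions $\varphi$ on $\R^k$ and $\kappa$ on $\R$, both of integral $1$, such
that $\varphi$ is radial, $\spt\varphi\subset\mathbf B(0,1)$, and
$\spt\kappa\subset[1,2]$. The constants $C$ and those implicit in $O(\cdot)$
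depend only on $n$, and on the test function $\theta$ in \ref{lem:synthesis} or
$\psi$ in \ref{lem:field} where one is present.

\section{Preliminaries}

We collect facts from harmonic analysis in
\ref{mini:max}--\ref{lem:synthesis} and characterise books in \ref{lem:book}.

\begin{miniremark}\label{mini:max}
For $h:\R^k\times(0,\infty)\to\R$ and $\alpha\ge1$, let
\[
 N_\alpha h(\xi)=\sup\{|h(\xi',r)|:|\xi'-\xi|<\alpha r\},\qquad N=N_1 .
\]
Then, $\|N_\alpha h\|_1\le C\alpha^k\|Nh\|_1$. If $h$ is a Borel function and a
measure $\sigma$ satisfies $\sigma(\mathbf B(\xi,r)\times(0,r))\le c\,r^k$ for
all $\xi$ and $r$, then $\int|h|\ud\sigma\le Cc\|Nh\|_1$. See \cite[Chapter II,
Section 2]{Ste} for both facts.
\end{miniremark}

\begin{theorem}[Dorronsoro \cite{Dor}]\label{thm:Dor}
Suppose $A:\R^k\to\R^d$, $\Lip A\le\epsilon$, and
\[
 \beta(\xi,r)=\inf\Big\{r^{-k-1}\int_{\mathbf B(\xi,r)}|A-\ell|:
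 \text{$\ell$ affine}\Big\}.
\]

Then, $\beta\le C\epsilon$ and $\int_0^R\int_{\mathbf B(\xi,R)}\beta(\zeta,r)^2
\ud\zeta\ud r/r\le C\epsilon^2R^k$ for all $\xi$ and $R$.
\end{theorem}

\begin{lemma}\label{lem:synthesis}
Suppose $\theta$ is smooth, $\spt\theta\subset\mathbf B(0,1)$, and
$\int\theta=0$. Suppose $J$ is a Borel function on $\R^k\times(0,\infty)$ which
is bounded on $\R^k\times[r,\infty)$ for each $r>0$ and vanishes for large $r$,
\[
 h(\xi,r)=\int_r^\infty(\theta_t*J(\cdot,t))(\xi)\frac{\mathrm dt}t,\qquad
 \mathscr S(\xi)^2=\int_0^\infty\int_{\mathbf B(\xi,t)}J(\zeta,t)^2\ud\zeta
 \frac{\mathrm dt}{t^{k+1}},
\]
and $\|\mathscr S\|_1<\infty$.

Then, $\|Nh\|_1\le C\|\mathscr S\|_1$, and $\lim_{r\to0+}h(\xi,r)$ exists in
$\R$ for almost all $\xi$.
\end{lemma}

\begin{proof}
First, we consider $J$ with $I=\iint J^2\ud\zeta\ud t/t<\infty$. Since
$\int_0^\infty|\hat\theta(t\zeta)|^2\ud t/t\le C$, Plancherel's theorem shows
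that $h_0=\int_0^\infty\theta_t*J(\cdot,t)\ud t/t$ converges in $\mathbf L_2$
with $\|h_0\|_2^2\le CI$. For $|\xi'-\xi|<r$, the function
\[
 \zeta\mapsto1_{t>r}\,\theta_t(\xi'-\zeta)-(\varphi_r*\theta_t)(\xi-\zeta)
\]
is supported in $\mathbf B(\xi,2\max\{r,t\})$ and bounded by
$C\min\{r/t,t/r\}\max\{r,t\}^{-k}$. Hence,
\[
 |h(\xi',r)-(\varphi_r*h_0)(\xi)|\le C\int_0^\infty\min\{r/t,t/r\}\,
 \mathbf M(J(\cdot,t))(\xi)\frac{\mathrm dt}t .
\]
The function $G=(\int_0^\infty\mathbf M(J(\cdot,t))^2\ud t/t)^{1/2}$ satisfies
$\|G\|_2^2\le CI$. The right hand side above is at most $CG(\xi)$ and tends to
$0$ with $r$ if $G(\xi)<\infty$. Thus $\|Nh\|_2^2\le CI$, and $h(\cdot,r)\to h_0$
almost everywhere.

In general, given $\tau>0$, let $O=\{\mathscr S>\tau\}$, and let $D$ be the set
of $(\zeta,t)$ such that $O$ covers more than half of $\mathbf B(\zeta,t)$.
Define $J'=0$ on $D$ and $J'=J$ elsewhere, and let $h'$ correspond to $J'$.
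Fubini's theorem gives
\[
 \iint(J')^2\ud\zeta\frac{\mathrm dt}t\le C\int_{\{\mathscr S\le\tau\}}
 \mathscr S^2<\infty .
\]
If $(\zeta,t)\in D$ and $|\xi-\zeta|\le2t$, then $\mathbf M1_O(\xi)>3^{-k}/2$.
So, for $\xi$ outside a set of measure at most $C|O|$, we have
$h(\xi',r)=h'(\xi',r)$ whenever $|\xi'-\xi|<r$. The first paragraph now yields
\[
 |\{Nh>\tau\}|\le C|\{\mathscr S>\tau\}|+C\tau^{-2}
 \int_{\{\mathscr S\le\tau\}}\mathscr S^2 .
\]
Integrating in $\tau$ gives the estimate. Letting $\tau\to\infty$ gives the
convergence.
\end{proof}

\begin{lemma}\label{lem:book}
Suppose $T\in\mathbf G(n,k)$, $Z$ is an $m$ dimensional varifold in $\R^n$,
$\|Z\|(T)=0$, $\delta Z=0$ in $\R^n\setminus T$, and $S$ is spanned by $T$ and
$x$ for $Z$ almost all $(x,S)$.

Then, $Z=\book(T,\mu)$ for a unique finite measure $\mu$.
\end{lemma}

\begin{proof}
Write $x=t+\sigma\nu$ with $t\in T$, $\sigma>0$, and $\nu\in\Sigma(T)$. Let $g$
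be a test function on $T\times(0,\infty)$, let $F$ be smooth on $\Sigma(T)$, and
let $v\in T$. On the plane spanned by $T$ and $x$, the fields $gFv$ and $gF\nu$
have divergences $F\partial_vg$ and $F\partial_\sigma g$. Thus
$g\mapsto\int gF\ud\|Z\|$ has distributional derivative zero and equals $c(F)$
times Lebesgue measure. The functional $c$ is linear and monotone, so it is
represented by a measure $\mu$.
\end{proof}

\section{Vector fields adapted to a Lipschitzian graph}

We introduce coordinates in \ref{mini:coord}, compute divergences in them in
\ref{lem:div}, and construct our test fields in \ref{lem:field}.

\begin{miniremark}\label{mini:coord}
Suppose $A:\R^k\to\R^d$ with $\Lip A\le\epsilon$, where $\epsilon>0$ is small
depending on $n$. Let $\Gamma$ be its graph and $\beta$ be as in \ref{thm:Dor}.
For $y\in\R^k$ and $s>0$, let
\[
 \bar A(y,s)=(\varphi_s*A)(y),\qquad a(y,s)=(\varphi_s*\Der A)(y)=\Der_y\bar A .
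\]
Let $\mathscr B$ be the linear span of the functions
$(y,s)\mapsto(\theta_s*\partial_iA_l)(y)$, where $\theta$ is smooth,
$\spt\theta\subset\mathbf B(0,1)$, and $\int\theta=0$. Subtracting an affine
function from $A$ and integrating by parts, we see that each member of $\mathscr
B$ is bounded by a multiple of $\beta(y,s)$. With $p$ denoting the variable of
$\theta$, we have
\begin{equation}\label{eq:dilate}
 s\,\partial_j\theta_s=(\partial_j\theta)_s,\qquad
 s\,\partial_s\theta_s=-s\sum_j\partial_j(p_j\theta)_s
\end{equation}
for every test function $\theta$. Hence $\mathscr B$ is invariant under
$s\partial_j$ and $s\partial_s$. Since $\varphi$ is even, $\mathscr B$ contains
the components of $\partial_s\bar A$, $s\partial_ja$, $s\partial_sa$, and
$b_j=-(p_j\varphi)_s*\Der A$. Moreover,
\begin{equation}\label{eq:b}
 \partial_sa=\sum_j\partial_jb_j .
\end{equation}

Define linear maps $E:\R^k\to\R^n$ and $Q:\R^d\to\R^n$, depending smoothly on
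$a$, by
\[
 Ev=(v,av),\qquad Qz=(-a^*w,w)\quad\text{with $w=(1+aa^*)^{-1/2}z$}.
\]
Then $Q$ is an isometry onto the orthogonal complement of the image of $E$. Let
\[
 \Psi(y,z)=(y,\bar A(y,s))+Qz\quad\text{for $s=|z|>0$},\qquad
 \Psi(y,0)=(y,A(y)).
\]
The map $\Psi$ is continuous, and for $z\ne0$ we have
\[
 \Der\Psi(v,\zeta)=Ev+Q\zeta+O(\beta)|(v,\zeta)| .
\]
Thus $\Lip(\Psi-1_{\R^n})\le C\epsilon$. So $\Psi$ is a bi-Lipschitzian
homeomorphism of $\R^n$ which maps $\{z\ne0\}$ diffeomorphically onto
$\R^n\setminus\Gamma$.

From now on, $y$, $s$, $\omega=z/s$, $a$, $E$, $Q$, and $\beta=\beta(y,s)$ are
regarded as functions of $x\in\R^n\setminus\Gamma$. The symbols $\partial_j$,
$\partial_s$, and $\dive_y$ refer to the coordinates $(y,s,\omega)$. Let
$\nu=Q\omega$, let $P\in\mathbf G(n,m)$ be spanned by $\nu$ and the image of
$E$, and define
\[
 e(x,S)=|S-P|+\beta .
\]
Inverting $\Der\Psi$, we obtain
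\begin{equation}\label{eq:diff}
\begin{gathered}
 \Der y\circ E=1+O(\beta),\qquad\Der y\circ Q=O(\beta),\qquad
 \grad s=\nu+O(\beta),\\
 s\Der\omega=(1-\omega\otimes\omega)Q^*+O(\beta),\qquad
 s\Der\nu=P^\perp+O(\beta).
\end{gathered}
\end{equation}
We also have $s|\Der E|+s|\Der Q|\le C\beta$.
\end{miniremark}

\begin{lemma}\label{lem:div}
Suppose $h$ and $w$ are smooth functions of $(y,s,\omega)$ with values in $\R$
and $\R^k$, and
\[
 M=|(h,w)|+s|\Der_{y,s}(h,w)|+|\Der_\omega(h,w)| .
\]

Then, for $x\in\R^n\setminus\Gamma$ and $S\in\mathbf G(n,m)$, there holds
\[
 \dive_S(h\nu+Ew)=\partial_sh+\dive_yw+O(Me/s).
\]
\end{lemma}

\begin{proof}
The derivative of the field is $O(M/s)$, so replacing $S$ by $P$ causes an
admissible error. By \eqref{eq:diff}, the terms containing $\Der\nu$ or $\Der E$
contribute $O(M\beta/s)$ to $\dive_P$. The remaining terms are $\Der h(\nu)+
\sum_j\Der w_j(Ee_j)$, where $e_1,\dots,e_k$ is the standard basis. By
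\eqref{eq:diff}, their sum is $\partial_sh+\dive_yw+O(M\beta/s)$.
\end{proof}

\begin{lemma}\label{lem:field}
Suppose $\psi$ is a smooth function on the unit sphere of $\R^d$.

Then, there exists a smooth vector field $X$ on $\R^n\setminus\Gamma$ such that
$|X|\le C$ and, for all $(x,S)$, with $F(x,S)=\Der s(SX)$,
\[
 |\dive_SX|\le Ce^2/s,\qquad|\Der y(SX)|\le Ce,\qquad|F-\psi(\omega)|\le Ce .
\]
If $\psi=1$, then also
\[
 \dive_SX\ge\frac{|S-P|^2}{4s}-\frac{C\beta^2}s,\qquad F=|S\nu|^2+O(\beta).
\]
\end{lemma}

\begin{proof}
Extend $\psi$ to be positively $1$-homogeneous, and let $G=\grad\psi(\omega)$
and $L=\Der^2\psi(\omega)$. Then $G\bullet\omega=\psi(\omega)$ and $L\omega=0$.
Put $X_0=QG$, so that $PX_0=\psi(\omega)\nu$ and
\[
 \Der X_0=QL\Der\omega+(\Der Q)G .
\]
As $PQL=0$, we have $|SQL|\le C|S-P|$. So, by \eqref{eq:diff}, the first summand
contributes $s^{-1}S\bullet QLQ^*+O(\beta e/s)$ to $\dive_SX_0$.

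The second summand is $O(\beta/s)$ and is linear in the derivatives of $a$. In
its contribution, we replace $S$ by $P$, and $\Der y$ and $\Der s$ by their
leading terms in \eqref{eq:diff}. This yields smooth functions $c_0,\dots,c_k$
of $(a,\omega)$, determined by $\psi$, with
\[
 \dive_SX_0=s^{-1}S\bullet QLQ^*+\sum_{j=1}^kc_j\bullet\partial_ja
 +c_0\bullet\partial_sa+O(\beta e/s).
\]
We remove the linear terms by means of
\[
 h=s\sum_{j=1}^kc_j\bullet\partial_ja,\qquad
 w_j=-s\,c_j\bullet\partial_sa+c_0\bullet b_j .
\]
By the properties of $\mathscr B$, these functions satisfy $M\le C\beta$ in
\ref{lem:div}. In $\partial_sh+\dive_yw$, the terms $\pm
s\,c_j\bullet\partial_j\partial_sa$ cancel, and the terms in which some $c_j$ is
differentiated are $O(\beta^2/s)$. With \eqref{eq:b}, we get
\[
 \partial_sh+\dive_yw=\sum_{j=1}^kc_j\bullet\partial_ja+c_0\bullet\partial_sa
 +O(\beta^2/s).
\]
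By \ref{lem:div}, the field $X=X_0-h\nu-Ew$ therefore satisfies $X=X_0+O(\beta)$
and
\[
 \dive_SX=s^{-1}S\bullet QLQ^*+O(\beta e/s).
\]
Since $QLQ^*=P^\perp QLQ^*P^\perp$, we have $|S\bullet QLQ^*|\le CS\bullet
P^\perp\le Ce^2$. The other two estimates follow from $SX=\psi(\omega)\nu+O(e)$
and \eqref{eq:diff}. If $\psi=1$, then $X_0=\nu$ and $QLQ^*=P^\perp$, and the
last assertions follow by Young's inequality.
\end{proof}

\section{The maximal estimate}

We derive an evolution equation for the moments of the pages in
\ref{lem:moments} and close the estimates in \ref{thm:maximal}. The notation of
\ref{mini:coord} remains in force.

\begin{miniremark}\label{mini:setup}
Suppose $V$ is an $m$ dimensional varifold in $\R^n\setminus\Gamma$ with bounded
support such that $\|V\|$ and $\|\delta V\|$ are finite measures over
$\R^n\setminus\Gamma$. For $\xi\in\R^k$ and $r>0$, define
\begin{gather*}
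 W(\xi,r)=\{x:|y-\xi|\le r,\ r\le s\le2r\},\qquad
 \rho(\xi,r)=r^{-m}\|V\|(W(\xi,r)),\\
 \lambda(Y)=\|\delta V\|(Y)+\int_{Y\times\mathbf G(n,m)}\frac{e^2}s\ud V,
 \qquad\Lambda_\alpha(\xi)=\int_{\{|y-\xi|\le\alpha s\}}s^{-k}\ud\lambda,
\end{gather*}
where $Y$ is a Borel subset of $\R^n\setminus\Gamma$. Fubini's theorem gives
$\|\Lambda_\alpha\|_1=C\alpha^k\|\lambda\|$ and, similarly,
\begin{equation}\label{eq:apriori}
 \|N\rho\|_1\le C\int s^{-1}\ud\|V\| .
\end{equation}
A point $x$ lies in $W(\xi,r)$ if and only if $s/2\le r\le s$ and
$|\xi-y|\le r$, and then $\beta(y,s)\le C\beta(\xi,3r)$. So Fubini's theorem,
\ref{mini:max}, and \ref{thm:Dor} yield
\begin{gather}
 \int\frac{\beta^2}s\ud\|V\|\le C\iint\rho(\xi,r)\beta(\xi,3r)^2\ud\xi
 \frac{\mathrm dr}r\le C\epsilon^2\|N\rho\|_1,\label{eq:carleson}\\
 \|V\|\{|y-\xi|\le R,\ s\le\tau\}\le C\tau\int_{\mathbf B(\xi,2R)}N\rho
 \quad\text{for $0<\tau\le R$}.\label{eq:mass}
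\end{gather}
Finally, for $\psi$ and $F$ as in \ref{lem:field}, we define the \emph{moment}
\[
 u_\psi(\xi,r)=r^{-1}\int(\varphi_r*\varphi_r)(\xi-y)\,\kappa(s/r)\,F\ud V .
\]
\end{miniremark}

\begin{lemma}\label{lem:moments}
Suppose $V$ is as in \ref{mini:setup}, $\|\lambda\|<\infty$, and
$\|N\rho\|_1<\infty$.

Then, $\lim_{r\to0+}u_\psi(\xi,r)$ exists in $\R$ for almost all $\xi$, and
\[
 \|Nu_\psi\|_1\le C\big(\|\lambda\|+\|\lambda\|^{1/2}\|N\rho\|_1^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Abbreviate $u=u_\psi$ and
\[
 j(\xi,r)=r^{-m}\int_{W(\xi,r)\times\mathbf G(n,m)}e\ud V,\qquad
 q(\xi,r)=r^{-k}\lambda\{|y-\xi|\le2r,\ r\le s\le2r\}.
\]
We will show that
\begin{equation}\label{eq:evolution}
 r\,\partial_ru=\sum_{i=1}^k\big((\partial_i\varphi)_r*J_i(\cdot,r)+
 (p_i\varphi)_r*J_i'(\cdot,r)\big)+O(q),\qquad|J_i|+|J_i'|\le Cj .
\end{equation}
The derivative falls either on $r^{-1}\kappa(s/r)$ or on
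$\varphi_r*\varphi_r$.

For the first contribution, let $\hat\kappa(\sigma)=\sigma\kappa(\sigma)$ and
$g(y)=(\varphi_r*\varphi_r)(\xi-y)$. Then
$r\partial_r(r^{-1}\kappa(s/r))=-\partial_s(\hat\kappa(s/r))$. Testing $\delta
V$ with $g\hat\kappa(s/r)X$, we find that this contribution equals
\[
 \int\hat\kappa(s/r)\Der g(\Der y(SX))\ud V+\int g\hat\kappa(s/r)\dive_SX\ud V
 -\delta V(g\hat\kappa(s/r)X).
\]
By \ref{lem:field}, the last two terms are $O(q)$, and the first is
$\sum_i((\partial_i\varphi)_r*J_i(\cdot,r))(\xi)$ with
\[
 J_i(\xi,r)=-r^{-1}\int\varphi_r(\xi-y)\hat\kappa(s/r)\Der y_i(SX)\ud V=O(j).
\]

For the second contribution, let $v(\xi,r)=r^{-1}\int\varphi_r(\xi-y)\kappa(s/r)
F\ud V$. By \eqref{eq:dilate}, this contribution equals
$-2\sum_i(p_i\varphi)_r*(r\partial_iv)$. With
$w=\varphi_r(\xi-y)\kappa(s/r)\psi(\omega)e_i$, we infer from \ref{lem:field}
and \ref{lem:div} that
\[
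 r\,\partial_iv(\xi,r)=-\int\dive_yw\ud V+O(j)=-\delta V(Ew)+O(j).
\]
Here $|\delta V(Ew)|\le Cr^{-k}\|\delta V\|(W(\xi,r))$, and the convolution of
this term with $(p_i\varphi)_r$ is $O(q)$. This proves \eqref{eq:evolution}.

As $u(\cdot,r)=0$ for large $r$, we may integrate \eqref{eq:evolution} from $r$
to $\infty$ with respect to $\mathrm dt/t$. If $|\xi'-\xi|<r$, then
$\int_r^\infty q(\xi',t)\ud t/t\le C\Lambda_3(\xi)$. So the remainder converges
for almost all $\xi$, and its maximal function has $\mathbf L_1$ norm at most
$C\|\lambda\|$. The kernels $\partial_i\varphi$ and $p_i\varphi$ have integral
zero. By H\"older's inequality, $j(\xi,r)^2\le C\rho(\xi,r)r^{-k}
\lambda(W(\xi,r))$, so the square functions of $J_i$ and $J_i'$ satisfy
\[
 \mathscr S^2\le C\,(N\rho)\Lambda_2,\qquad
 \|\mathscr S\|_1\le C\|N\rho\|_1^{1/2}\|\lambda\|^{1/2}.
\]
We conclude by \ref{lem:synthesis}.
\end{proof}

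\begin{theorem}\label{thm:maximal}
Suppose $V$ is as in \ref{mini:setup} and $\epsilon$ is sufficiently small
depending on $n$.

Then, with $\Delta=\|\delta V\|(\R^n\setminus\Gamma)$, there holds
$\|N\rho\|_1+\|\lambda\|\le C\Delta$.
\end{theorem}

\begin{proof}
We take $\psi=1$ in \ref{lem:field}, and note $|S\nu|^2\ge1-|S-P|^2$.

\emph{Step 1: if $\int s^{-1}\ud\|V\|<\infty$, then $\|N\rho\|_1\le
C\|\lambda\|$.} Both sides are finite, by \eqref{eq:apriori} and since $e$ is
bounded. For small $\epsilon$, we have $F\ge1/2-|S-P|^2$. By compactness,
finitely many functions of the form
\[
 (p,\sigma)\mapsto(\varphi*\varphi)((p_i-p)/\tau_i)\,\kappa(\sigma/\tau_i),
 \qquad p_i\in\R^k,\ \tau_i>0,
\]
have positive sum on $\mathbf B(0,1)\times[1,2]$. Consequently, $N\rho\le
C(N_\alpha u_1+\Lambda_\alpha)$ for some $\alpha$ determined by $n$. The claim
follows from \ref{mini:max} and \ref{lem:moments} by absorption.

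\emph{Step 2: the tilt energy.} For $t>0$, let $\chi(s)=s/(s+t)$, so that
$0\le\chi'\le\chi/s\le1/t$. We may test $\delta V$ with $\chi(s)X$. Indeed,
$\spt\|V\|$ is bounded, and a cutoff between $s=\tau$ and $s=2\tau$ causes an
error of at most $Ct^{-1}\|V\|\{s\le2\tau\}$, which tends to $0$ with $\tau$.
Thus
\[
 \int(\chi\dive_SX+\chi'F)\ud V\le C\Delta .
\]
Since $|S\nu|^2$ is also nonnegative, we have $|S\nu|^2\ge(1-|S-P|^2)/8$. So
\ref{lem:field} gives
\[
 \chi\dive_SX+\chi'F\ge\frac\chi{8s}|S-P|^2+\Big(\frac18-C\epsilon\Big)\chi'
 -C\frac\chi s\beta^2 .
\]
For small $\epsilon$, we obtain
\begin{equation}\label{eq:energy}
 \int\frac\chi se^2\ud V+\int\chi'\ud\|V\|\le C\Delta+C\int\frac\chi s\beta^2
 \ud\|V\| .
\end{equation}

\emph{Step 3: absorption.} The varifold $V_t=\chi(s)V$ satisfies the hypothesis
of Step 1, and
\[
 \|\delta V_t\|(\R^n\setminus\Gamma)\le\Delta+C\int\chi'\ud\|V\| .
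\]
Let $\rho_t$ and $\lambda_t$ correspond to $V_t$. By Step 1, \eqref{eq:energy},
and \eqref{eq:carleson} for $V_t$,
\[
 \|N\rho_t\|_1+\|\lambda_t\|\le C\|\lambda_t\|\le C\Delta+
 C\epsilon^2\|N\rho_t\|_1<\infty .
\]
We absorb the last term. As $\chi\uparrow1$ for $t\downarrow0$, monotone
convergence completes the proof.
\end{proof}

\section{Traces and uniqueness of tangent cones}

We prove Theorem \ref{Thm:estimate} in \ref{thm:graph}, Theorem \ref{Thm:main}
in \ref{thm:C1}, Theorem \ref{Thm:unique} in \ref{cor:rect} and
\ref{rem:integral}, and Corollary \ref{Cor:currents} in \ref{thm:currents}.

\begin{theorem}\label{thm:graph}
Suppose $\Gamma$ is as in \ref{mini:coord} with $\epsilon$ as in
\ref{thm:maximal}, $V$ is an $m$ dimensional varifold in $\R^n$ with compact
support, $\|V\|(\Gamma)=0$, and $\Delta=\|\delta V\|(\R^n\setminus\Gamma)<\infty$.

Then, the following four statements hold.
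\begin{enumerate}
\item For $\tau>0$, the set of $b\in\Gamma$ with $\sup_{r>0}r^{-m}\|V\|\,\mathbf
B(b,r)>\tau$ has $\HH^k$ measure at most $C\Delta/\tau$.
\item For $\HH^k$ almost all $b\in\Gamma$, there exists $\mu_b$ such that
$V_{b,r}\to\book(\Tan(\Gamma,b),\mu_b)$ as $r\to0+$.
\item There holds $\int_\Gamma\|\mu_b\|\ud\HH^k\,b\le C\Delta$.
\item The first variation $\delta V$ is a measure with $\|\delta V\|(\R^n)\le
C\Delta$ and
\[
 (\delta V)\restrict\Gamma=-\Big(\int\nu\ud\mu_b\,\nu\Big)\,\HH^k\restrict\Gamma .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We apply \ref{mini:setup}--\ref{thm:maximal} to the restriction of $V$ to
$\R^n\setminus\Gamma$. For $b=(\xi,A(\xi))$, the inequality \eqref{eq:mass} gives
\begin{equation}\label{eq:ratio}
 r^{-m}\|V\|\,\mathbf B(b,r)\le C\,\mathbf M(N\rho)(\xi),
\end{equation}
which implies (1).

To prove (2), fix a countable family of smooth functions $\psi$ which is dense
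among the continuous functions on the unit sphere of $\R^d$. Almost every $\xi$
has the following properties: $A$ is differentiable at $\xi$; $\mathbf
M(N\rho)(\xi)<\infty$; $\Lambda_\alpha(\xi)<\infty$ for every positive integer
$\alpha$; and $u_\psi(\xi,r)$ converges as $r\to0+$ for each $\psi$ in the
family, by \ref{lem:moments}. Fix such $\xi$. Let $b=(\xi,A(\xi))$ and
$T=\Tan(\Gamma,b)$, let $E_0$ and $Q_0$ correspond to $a=\Der A(\xi)$, and let
$\gamma(\xi)=\det(E_0^*E_0)^{1/2}$.

The construction in \ref{mini:coord} commutes with rescaling about $b$, and the
rescalings of $A$ converge locally uniformly to $\Der A(\xi)$. Hence the
rescalings of $\Psi$, which are uniformly bi-Lipschitzian, converge locally
uniformly to $(p,z)\mapsto E_0p+Q_0z$, and their inverses converge as well.
Locally uniformly in $\R^n\setminus T$, the rescaled functions $\beta$ tend to
$0$, and the rescaled functions $y$, $s$, $\omega$, $\nu$, and $P$ tend to those
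associated with the linear function $\Der A(\xi)$.

By \eqref{eq:ratio}, each sequence of radii tending to $0$ has a subsequence
along which $V_{b,r}$ converges to a varifold $Z$. By \eqref{eq:mass}, we have
$\|Z\|(T)=0$. If $K$ is a compact subset of $\R^n\setminus T$, then, for some
$\alpha$ and all small $r$,
\[
 b+rK\subset\{|y-\xi|\le\alpha s,\ r/\alpha\le s\le\alpha r\}.
\]
Since $\Lambda_\alpha(\xi)<\infty$, it follows that
\begin{equation}\label{eq:vanish}
 r^{-k}\lambda(b+rK)\to0\quad\text{as $r\to0+$}.
\end{equation}
Thus $Z$ satisfies the hypotheses of \ref{lem:book}, and $Z=\book(T,\mu)$ for
some $\mu$. From $|F-\psi(\omega)|\le Ce$, \eqref{eq:ratio}, and
\eqref{eq:vanish}, we get
\[
 \lim_{r\to0+}u_\psi(\xi,r)=\gamma(\xi)\int\psi(Q_0^*\nu)\ud\mu\,\nu .
\]
The left hand side does not depend on the subsequence. Therefore, neither does
$\mu$, and (2) follows. The formula also shows that $\mu_b$ depends measurably
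on $b$.

By (2), we have
\[
 \gamma(\xi)\|\mu_b\|=\lim_{r\to0+}r^{-1}\int\varphi_r(\xi-y)\kappa(s/r)
 \ud\|V\|\le C\,N\rho(\xi).
\]
Since $\gamma$ is the Jacobian of $\xi\mapsto(\xi,A(\xi))$, this implies (3).

To prove (4), let $\theta$ be a smooth vector field with compact support, and
let $\zeta(\sigma)=\int_0^\sigma\kappa$. Then
\[
 \int\zeta(s/r)\dive_S\theta\ud V=\delta V(\zeta(s/r)\theta)-
 \int_{\R^k}I(\xi,r)\ud\xi,
\]
where
\[
 I(\xi,r)=r^{-1}\int\varphi_r(\xi-y)\kappa(s/r)\Der s(S\theta)\ud V .
\]
As $r\to0+$, the left hand side tends to $\delta V(\theta)$, because
$\|V\|(\Gamma)=0$. The first term on the right tends to the integral of $\theta$
against the finite measure representing $\delta V$ in $\R^n\setminus\Gamma$. We
have $|I(\xi,r)|\le C\sup|\theta|\,N\rho(\xi)$. By (2) and \eqref{eq:diff},
\[
 I(\xi,r)\to\gamma(\xi)\,\theta(b)\bullet\int\nu\ud\mu_b\,\nu\quad
 \text{for almost all $\xi$}.
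\]
As $N\rho$ is summable, dominated convergence and (3) yield (4).
\end{proof}

\begin{theorem}\label{thm:C1}
Suppose $U$ is open in $\R^n$, $B$ is a relatively closed $k$ dimensional
submanifold of class $1$ of $U$, $V$ is an $m$ dimensional varifold in $U$,
$\|V\|(B)=0$, and $\|\delta V\|(K\setminus B)<\infty$ for compact $K\subset U$.

Then, the three statements of Theorem \ref{Thm:main} hold.
\end{theorem}

\begin{proof}
The statements are local. After a rotation, $B$ agrees near a given point with
the graph $\Gamma$ of a function $A$ on $\R^k$ with $\Lip A\le\epsilon$, by
Kirszbraun's theorem. Let $\zeta\ge0$ be smooth, supported in that
neighbourhood, and equal to $1$ near the point. Since
\[
 \delta(\zeta V)(\theta)=\delta V(\zeta\theta)-\int\Der\zeta(S\theta)\ud V,
\]
we may apply \ref{thm:graph} to $\zeta V$.
\end{proof}

\begin{corollary}\label{cor:rect}
Suppose $V$ is an $m$ dimensional varifold in $U$ and $\|\delta V\|$ is a Radon
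measure.

Then, every $k$ dimensional submanifold $B$ of class $1$ of $U$ satisfies
$\|V\|(B)=0$ and statements (2) and (3) of Theorem \ref{Thm:main}. In
particular, $V_{b,r}$ converges to a book for $\HH^k$ almost all $b$ in any
countably $(\HH^k,k)$ rectifiable subset of $U$.
\end{corollary}

\begin{proof}
The $m$ dimensional density of $\|V\|$ is finite $\|V\|$ almost everywhere by
\cite[40.5]{Sim83}. So $\|V\|(B)=0$ by \cite[2.10.19\,(1)]{Fed}. As $B$ is
relatively closed in some open set, \ref{thm:C1} applies. A countably
$(\HH^k,k)$ rectifiable set is almost covered by countably many such $B$, see
\cite[3.2.29]{Fed}.
\end{proof}

\begin{remark}\label{rem:integral}
If $V$ is integral, then $\mu_b$ is a finite sum of Dirac measures with integer
weights for almost all $b$. Indeed, the limit is integral away from its spine by
\eqref{eq:vanish} and \cite[6.4]{All72}, and the density of $\book(T,\mu)$ at
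the points of $H(T,\nu)$ is $\mu\{\nu\}$.
\end{remark}

\begin{remark}\label{rem:NV}
If $V$ is integral with bounded mean curvature, then the set of points of
$\spt\|V\|$ at which no tangent cone is a multiple of a plane is countably
$(\HH^k,k)$ rectifiable by \cite{NV}. So \ref{cor:rect} applies to this set.
\end{remark}

\begin{remark}
Applying \ref{cor:rect} to $V\times\R$, we see that a one-dimensional varifold
with locally bounded first variation has a unique tangent varifold at every
point. In the stationary case, this removes the hypothesis of \cite[Theorem
4.2]{Lia} that some tangent varifold be rectifiable.
\end{remark}

\begin{theorem}\label{thm:currents}
Suppose $R$ is an $m$ dimensional absolutely area minimising integral current in
$\R^n$, and $R_{b,r}$ is its image under $x\mapsto(x-b)/r$.

Then, for $\|\partial R\|$ almost all $b$, the currents $R_{b,r}$ converge as
$r\to0+$ to a finite integer combination of oriented pages with a common spine.
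\end{theorem}

\begin{proof}
Let $V$ be the integral varifold with $\|V\|=\|R\|$. Given a smooth vector field
$\theta$ with compact support, let $h(t,x)=h_t(x)=x+t\theta(x)$. By the homotopy
formula \cite[4.1.9]{Fed}, the current $h_{t\#}R-h_\#([0,t]\times\partial R)$
has the same boundary as $R$. Comparing masses for $t\to0+$ gives the well-known
estimate $-\delta V(\theta)\le\int|\theta|\ud\|\partial R\|$. Hence
$\|\delta V\|\le\|\partial R\|$.

Since $\partial R$ is rectifiable, \ref{cor:rect} and \ref{rem:integral} show
the following at $\|\partial R\|$ almost every $b$. The measure $\|\partial R\|$
has finite density and an approximate tangent plane $T$, and $V_{b,r}$ converges
to a book with spine $T$ and finitely many pages $H_i$ with multiplicities
$n_i$. By the compactness theorem \cite[4.2.17]{Fed}, the family $R_{b,r}$ is
precompact as $r\to0+$. Each limit is a locally integral current whose weight is
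bounded by that of the book and whose boundary is supported in $T$. By the
constancy theorem, it is a combination of the oriented pages $H_i$ with integer
coefficients of modulus at most $n_i$. The set of limits is therefore finite. It
is also connected, since $R_{b,r}$ depends continuously on $r$. So it has one
element.
\end{proof}

\section{Traces of functions of generalised bounded variation}

This section contains the precise form of Theorem \ref{Thm:BV}.

\begin{theorem}\label{thm:BV}
Suppose $V$, $B$, and $\mu_b$ are as in \ref{cor:rect}, $T_b=\Tan(B,b)$, $f$ is
a real valued $\|V\|+\|\delta V\|$ measurable function of generalised bounded
variation with respect to $V$, and $E(t)=\{x:f(x)>t\}$.

Then, the following three statements hold.
\begin{enumerate}
\item For $\HH^k$ almost all $b\in B$, there exists a measure $\mu_b^f$ over
$\Sigma(T_b)\times\overline\R$, with first marginal $\mu_b$, such that
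\[
 \lim_{r\to0+}r^{-m}\int g\Big(\frac{x-b}r,f(x)\Big)\ud\|V\|\,x=
 \iint_{H(T_b,\nu)}g(x,\tau)\ud\HH^m\,x\ud\mu_b^f\,(\nu,\tau)
\]
for all continuous $g$ with compact support in $\R^n\times\overline\R$.
\item For almost all $t$, there holds
\[
 (V\partial E(t))\restrict B=\Big(\int(1_{\tau>t}-1_{f(b)>t})\,\nu
 \ud\mu_b^f\,(\nu,\tau)\Big)\,\HH^k\restrict B .
\]
\item If $f\in\mathbf T(V)$, then, for $\HH^k$ almost all $b\in B$ and every
Borel set $I\subset\overline\R$,
\[
 \int_{\Sigma(T_b)\times I}\nu\ud\mu_b^f=1_{f(b)\in I}\int\nu\ud\mu_b .
\]
\end{enumerate}
Here, $f(b)$ is defined for $\HH^k$ almost all $b$ with $\int\nu\ud\mu_b\ne0$,
and its value is immaterial for the other $b$.
\end{theorem}

\begin{proof}
By \cite[4.3]{MSII}, $\|V\partial E(t)\|$ is a Radon measure for almost all $t$.
For such $t$, the varifold $V^t=V\restrict E(t)\times\mathbf G(n,m)$ satisfies
\[
 \delta V^t=(\delta V)\restrict E(t)-V\partial E(t),
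\]
so it has traces $\mu_b^t$ by \ref{cor:rect}. Choose a countable dense set $D$
of such $t$. For almost all $b$, the measures $\mu_b^t$ exist for all $t\in D$,
are bounded by $\mu_b$, and are nonincreasing in $t$. Hence there is a unique
measure $\mu_b^f$ with first marginal $\mu_b$ and
\[
 \mu_b^f(\cdot\times(t,\infty])=\sup\{\mu_b^{t'}:t<t'\in D\}\quad
 \text{for $t\in\R$}.
\]
Let $\pi$ be a subsequential limit of the measures over $\R^n\times\overline\R$
which occur on the left in (1). Its first marginal is $\|\book(T_b,\mu_b)\|$,
and
\[
 \pi(\cdot\times(t,\infty])\le\|\book(T_b,\mu_b^t)\|\le
 \pi(\cdot\times[t,\infty])\quad\text{for $t\in D$}.
\]
These conditions determine $\pi$, and (1) follows.

For each $b$, only countably many $t$ satisfy
$\mu_b^f(\Sigma(T_b)\times\{t\})>0$. So (1) and Fubini's theorem show that, for
almost all $t$, we have $\mu_b^t=\mu_b^f(\cdot\times(t,\infty])$ for almost all
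$b$. Applying Theorem \ref{Thm:main}\,(3) to $V$ and to $V^t$, we obtain (2).

If $f\in\mathbf T(V)$, then $\|V\|(B)=0$ and \cite[4.3, 4.5]{MSII} imply
$\|V\partial E(t)\|(B)=0$ for almost all $t$. By (2), for almost all $b$, the
two sides of (3) agree on $I=(t,\infty]$ for almost all $t$. They also agree on
$I=\overline\R$, hence on all Borel sets.
\end{proof}

\section{Connectedness and geodesic diameter}

We prove Corollary \ref{Cor:connected}. Once \ref{thm:graph} is available, the
usual isoperimetric argument for lower density ratio bounds, see
\cite[8.3]{All72}, works up to the boundary.

\begin{theorem}\label{thm:connected}
Suppose $U$ and $B$ are as in \ref{thm:C1}, $V$ is an $m$ dimensional varifold
in $U$, $\|V\|(B)=0$, $\Theta^m(\|V\|,x)\ge1$ for $\|V\|$ almost all $x$,
$h\in\mathbf L_m^{\mathrm{loc}}(\|V\|,\R^n)$, and $\delta V=-h\|V\|$ in
$U\setminus B$.

Then, the following three statements hold.
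\begin{enumerate}
\item Every decomposition of $V$ is locally finite.
\item If $\spt\|V\|$ is connected, then $V$ is indecomposable of type $\mathscr
E(U,\R)$.
\item If $m=2$, $U=\R^n$, and $\spt\|V\|$ is compact and connected, then
$\spt\|V\|$ has finite geodesic diameter.
\end{enumerate}
\end{theorem}

\begin{proof}
By \ref{thm:C1}, $\|\delta V\|$ is a Radon measure. So $V$ is rectifiable by
\cite[5.5\,(1)]{All72}. Given $x_0\in U$, choose $r_0>0$ such that $\mathbf
B(x_0,2r_0)$ is contained in $U$, such that $B$ either misses this ball or
agrees there with a rotated graph $\Gamma$ as in \ref{thm:graph}, and such that
\[
 \eta=\Big(\int_{\mathbf B(x_0,2r_0)}|h|^m\ud\|V\|\Big)^{1/m}
\]
is small depending on $n$. In the first case, let $\Gamma=\varnothing$.

Suppose $Z$ is a component of $V$ and $x\in\mathbf B(x_0,r_0)\cap\spt\|Z\|$.
Then $\delta Z=-h\|Z\|$ in $U\setminus B$ by \cite[5.1]{MSII}. Let
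$g(r)=\|Z\|\,\mathbf B(x,r)$. For almost all $0<r<r_0$, the restriction $Z_r$ of
$Z$ to $\mathbf B(x,r)$ satisfies
\[
 \|\delta Z_r\|(\R^n\setminus\Gamma)\le\eta\,g(r)^{1-1/m}+g'(r),
\]
as one sees by using radial cutoff functions and H\"older's inequality. The
isoperimetric inequality \cite[7.1]{All72} and \ref{thm:graph}\,(4) give
\[
 g(r)^{1-1/m}\le C\|\delta Z_r\|(\R^n)\le C\big(\eta\,g(r)^{1-1/m}+g'(r)\big).
\]
We absorb the first term and integrate to get $\|Z\|\,\mathbf B(x_0,2r_0)\ge
r_0^m/C$. The weights of the members of a decomposition add up to $\|V\|$, so
only finitely many of their supports meet $\mathbf B(x_0,r_0)$. This proves (1).

By \cite[Corollary 1]{MSII}, a rectifiable varifold with locally bounded first
variation, connected support, and only locally finite decompositions is
indecomposable of type $\mathscr E(U,\R)$. This gives (2). The diameter theorem
of \cite{MSIII} applies to two-dimensional varifolds in $\R^n$ of finite mass,
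with locally bounded first variation and density at least $1$, which are
indecomposable of type $\mathscr D(\R^n,\R)$. It bounds the geodesic diameter of
their support by a constant times $\|\delta V\|(\R^n)$. That number is finite
here by \ref{thm:C1}, so (3) follows from (2).
\end{proof}

\end{document}
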